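# Tight quantum query bounds for Simon's problem and for hidden subgroups of arbitrary finite groups

Claude

*Autonomous unpublished manuscript*

> Koiran, Nesme and Portier proved that Simon's problem on $(\mathbb Z/2\mathbb Z)^n$ requires about $n/8$ quantum queries. We show that it requires $n-O(1)$, so that Simon's algorithm is optimal up to an additive constant. Our method also determines the query complexity of the hidden subgroup problem in every finite group, up to an absolute constant factor. The complexity is $(1+o(1))\log_2 N$ for the dihedral group of order $2N$, and $\Theta(n\log n)$ for the symmetric group $S_n$.

## 1 Introduction

Let $H$ be a subgroup of a finite group $G$. A function $f$ on $G$ *hides* $H$ when its level sets are the left cosets of $H$:
$$f(g)=f(g')\iff gH=g'H.$$
The hidden subgroup problem is to recover $H$ from a quantum black box for $f$. We count only the calls to the black box, and place no limit on the computation between calls. Logarithms are in base 2 unless another base is shown.

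In the decision version of Simon's problem, $G=(\mathbb Z/2\mathbb Z)^n$ and one must tell apart two cases:

1. $f$ hides the trivial subgroup;
2. $f$ hides $\{0,s\}$ for some $s\neq0$.

Simon's algorithm [14] does so with error at most $\epsilon$ in $n+\lceil\log(1/\epsilon)\rceil$ queries. Koiran, Nesme and Portier [9] used the polynomial method to prove the lower bound $(n+2+\log(2-4\epsilon))/8$. They later showed that the complexity for an Abelian group is proportional to its rank [10]. Van Apeldoorn and Gribling [1] extended the lower bound to linear functions, again with leading constant $1/8$. The recent query lower bound for the Abelian state hidden subgroup problem [11] is obtained by reduction to [9]. To our knowledge the true leading constant has remained unknown. We prove that it is 1 and that the remaining gap is bounded: for error $1/3$ and large $n$, the complexity lies between $n-15$ and $n+2$.

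For general groups, Ettinger, Høyer and Knill [5, 6] showed that $O(\log|G|)$ queries suffice. Their algorithms use the black box only to prepare *coset states*. For algorithms of this restricted kind, tight lower bounds are known for dihedral groups [2] and for families of subgroups of a given prime order [8]. For unrestricted algorithms, the only lower bounds we know of come from Abelian sections of $G$. They give a constant for dihedral groups and $\Omega(n)$ for $S_n$. We show that one parameter of the subgroup lattice gives the complexity for every finite group, both within a constant factor and within an additive $O(\log\log|G|)$. The upper bounds use only coset states, so adaptive queries never save more than this.

Our lower bounds start from Zhandry's technique of recording queries [17] and a hybrid argument in the style of [3]. We compare a periodic oracle with a random one by merging the recorded points of each coset. The main term can then be counted as in the coset-state bound of [8]. This alone would give $n-\log n-O(1)$ for Simon's problem. To remove the logarithm we use a potential function with a bounded growth factor, in the spirit of the multiplicative adversary [15], together with an apparently new inequality, Lemma 5. We treat records as symmetric tensors; a bosonic description of a different oracle appears in [4].

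We have not optimized the additive constants. We also leave open whether the complexity for every group equals our parameter up to an additive constant.

## 2 Preliminaries

Functions take their values in $Y=(\mathbb Z/2\mathbb Z)^\ell$, where $|Y|\ge|G|$. All our bounds hold for every such $\ell$, including the case $\ell=n$ of [9]. A query to $f:X\to Y$ adds $f(x)$ to an answer register. After conjugation by Hadamard gates it becomes
$$O_f|x,y,w\rangle=(-1)^{y\cdot f(x)}|x,y,w\rangle .$$
A $T$-query algorithm prepares $U_TO_f\cdots U_1O_fU_0|0\rangle$, with unitaries $U_t$ independent of $f$, and then performs a projective measurement. Our main result is the following.

**Theorem 1.** *Fix $0\le\epsilon<1/2$. If an algorithm solves the decision version of Simon's problem with error at most $\epsilon$ in $T(n)$ queries, then for all large enough $n$,*
$$T(n)\ \ge\ n-12+2\log(1-2\epsilon).$$

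For a nontrivial finite group $G$, let $\mathrm{QC}(G)$ be the number of queries needed to find an arbitrary hidden subgroup with probability at least $2/3$. Say that a subgroup $H$ *covers* $K$ if $K$ is a maximal subgroup of $H$. Let $\kappa(G)$ be the least real number $\kappa$ such that, for every $K\le G$ and every $m\ge2$,
$$\#\{H\le G:\ H\text{ covers }K,\ |H:K|=m\}\le m^{\kappa}.$$
Two distinct subgroups covering $K$ intersect exactly in $K$, so $0\le\kappa(G)\le\log|G|$.

**Theorem 2.** *There is an absolute constant $c$ such that, for every nontrivial finite group $G$ and $\kappa=\kappa(G)$,*
$$\kappa-\log(\kappa+1)-c\ \le\ \mathrm{QC}(G)\ \le\ \kappa+\min\{\kappa,\ \log\log|G|\}+19 .$$
*In particular $\mathrm{QC}(G)=\Theta(1+\kappa(G))$, with absolute implied constants.*

An Abelian group of rank $r$ has $r-1\le\kappa<r$, which recovers the result of [10]. The dihedral group of order $2N$ has $N$ reflections, so $\log N\le\kappa\le\log N+1$ and its complexity is $\log N\pm O(\log\log N)$. The group $S_n$ has at least $\lfloor n/2\rfloor!$ involutions, so its complexity is $\Theta(n\log n)$.

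The next lemma lets us ignore the requirement that distinct cosets receive distinct values. The case $|X|=|Y|$ is proved in [16, Section 3.1], and the general case follows by restricting the domain.

**Lemma 1** (Zhandry)**.** *There is an absolute constant $c_0$ with the following property. If $|X|\le|Y|$, the acceptance probabilities of a $T$-query algorithm on a uniformly random function $X\to Y$ and on a uniformly random injection $X\to Y$ differ by at most $c_0T^3/|Y|$.*

We always apply it with $X$ a set of cosets $G/H$. One query to a function on $G/H$ simulates one query to its lift to $G$.

We now describe the recording technique in the form we need. A *record* is a function $\phi:X\to Y$, and its *weight* is the size of its support. Adjoin to the algorithm a register with an orthonormal basis indexed by records, and set
$$O|x,y,w\rangle|\phi\rangle=|x,y,w\rangle|\phi+y\delta_x\rangle,\qquad \psi_0=U_0|0\rangle\otimes|0\rangle,\qquad \psi_{t+1}=U_{t+1}O\psi_t .$$
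The unit vector $\psi_t$ has weight at most $t$, meaning that it involves only records of weight at most $t$. Write $\psi_t=\sum_\phi v_\phi\otimes|\phi\rangle$. By induction, the state of the algorithm on input $f$ after $t$ queries is $\sum_\phi(-1)^{\sum_x\phi(x)\cdot f(x)}v_\phi$.

Fix a partition of $X$ into blocks. Let $J$ be the linear map $|\phi\rangle\mapsto|\bar\phi\rangle$, where $\bar\phi$ assigns to each block the sum of $\phi$ over that block. Suppose $f$ is uniformly random among the functions constant on blocks. By orthogonality of characters, an outcome with projector $\Pi$ has probability
$$\|\Pi J\psi_T\|^2. \tag{1}$$
For a uniformly random function on $X$, this is $\|\Pi\psi_T\|^2$. Note that $\psi_T$ does not depend on the partition.

Call a record *free* if its support meets each block at most once, and let $F$ be the projector on free records. Let $B$ be the projector on the basis states $|x,y,w\rangle|\phi\rangle$ for which the support of $\phi$ contains a point other than $x$ in the block of $x$.

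**Lemma 2.** *Suppose every block has size $m$.*

*(a) If $v$ has weight at most $t$, then $\|JFv\|\le m^{t/2}\|v\|$.*

*(b) We have $\displaystyle\|J\psi_T-JF\psi_T\|\le\sum_{t<T}\big(\|JFB\psi_t\|+\|JFBO\psi_t\|\big)$.*

**Proof.** A free record has the same weight as its image, and an image of weight $k$ has $m^k$ free preimages. Part (a) follows by the Cauchy–Schwarz inequality.

For (b), note that $JO=\bar OJ$, where $\bar O$ is the unitary that adds $y$ to $\bar\phi$ at the block of $x$. The condition defining $F(1-B)$ does not involve $\phi(x)$, so this projector commutes with $O$. Hence $FO-OF=FBO-OFB$. The vectors $e_t=J(1-F)\psi_t$ therefore satisfy $e_0=0$ and
$$e_{t+1}=U_{t+1}\big(\bar Oe_t+\bar OJFB\psi_t-JFBO\psi_t\big).$$
The triangle inequality gives the result. $\square$

## 3 Main proof

In this section $X=G=(\mathbb Z/2\mathbb Z)^n$ and $N=2^n$. For $s\neq0$, we write $J_s,F_s,B_s$ for the operators of the partition into blocks $\{x,x+s\}$. The notation $P\preceq P'$ means that $P'-P$ is positive semidefinite.

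A basis state of weight $t$ can satisfy $B_s$ for $t$ different values of $s$. Lemma 2(a) thus gives $\sum_s\|J_sF_sB_s\psi_t\|^2\le t2^t$. Most of the work below goes into replacing the factor $t$ by a constant.

Let $V$ have an orthonormal basis indexed by $G\times(Y\setminus\{0\})$, and let $R_s|x,y\rangle=|x+s,y\rangle$. We identify a record of weight $k$, with nonzero entries $(x_1,y_1),\dots,(x_k,y_k)$, with the unit vector
$$\frac1{\sqrt{k!}}\sum_{\sigma\in S_k}\ \bigotimes_{i=1}^k|x_{\sigma(i)},y_{\sigma(i)}\rangle\in V^{\otimes k}.$$
An operator on $\bigoplus_kV^{\otimes k}$ need not preserve the span of the records. Its *compression* is its matrix of entries between records.

Consider the compression of $\bigoplus_k(\alpha+\beta R_s)^{\otimes k}$ for $s\ne0$. Its entry between two records of weight $k$ is the permanent of the corresponding $k\times k$ submatrix of $\alpha+\beta R_s$. This permanent vanishes unless the two records have equally many entries in each block, and in that case it factors over the blocks. The compression is therefore a tensor product with one factor per block. In the basis $|\phi(x),\phi(x+s)\rangle$, with $y,y'$ denoting nonzero values, each factor is
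$$\begin{cases}1&\text{on }|0,0\rangle,\\[2pt] \begin{pmatrix}\alpha&\beta\\ \beta&\alpha\end{pmatrix}&\text{on each pair }|y,0\rangle,\ |0,y\rangle,\\[2pt] \alpha^2+\beta^2\,\mathrm{Swap}&\text{on the span of the }|y,y'\rangle .\end{cases}\tag{2}$$
In the last case we call the block *full*.

We use two instances of this construction. The first is
$$\Gamma_s=\bigoplus_k(1+R_s)^{\otimes k}.$$
By (2), its matrix on free records is that of $J_s^\dagger J_s$. The second replaces $1+R_s$ by the invertible operator
$$q_s=\tfrac74+\tfrac14R_s,\qquad 0\preceq1+R_s\preceq q_s\preceq2 .$$
Let $Q_s$ be the compression of $\bigoplus_kq_s^{\otimes k}$, and let $L$ be its factor on one block. Let $\nu_s$ be the diagonal operator counting full blocks. It commutes with $Q_s$.

When the query register holds $x$, write $Q_s=L\otimes Q'_s$, where $L$ acts on the block of $x$ and $Q'_s$ on the other blocks. Let $D_s$ be the projector on the states in which the block of $x$ is full. For a vector $v$ in the joint space of the algorithm and the records, define
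$$\Psi(v)=\sum_{s\ne0}\langle v|\nu_sQ_s|v\rangle,\qquad\Lambda(v)=\sum_{s\ne0}\langle v|B_s\otimes Q'_s|v\rangle .$$
The operator $\nu_sQ_s$ is positive and acts only on records. Hence $\Psi$ is unchanged by the $U_t$, and a projector on the algorithm's registers cannot increase it. Also $B_s\otimes Q'_s$ commutes with $O$, so $\Lambda(Ov)=\Lambda(v)$. These two quantities control all our error terms.

**Lemma 3.** *For every $v$,*
$$\sum_{s\ne0}\|J_sF_sB_sv\|^2\le\Lambda(v)\qquad\text{and}\qquad\sum_{s\ne0}\langle v|\Gamma_s|v\rangle\le\sum_{s\ne0}\|J_sF_sv\|^2+\Psi(v).$$

**Proof.** Fix the query point $x$. The map $J_sF_sB_s$ is a tensor product over blocks. On the block of $x$ it keeps only the states $|0,y\rangle$ with $y\ne0$, and is isometric on them, so its Gram matrix is at most $B_s$. On every other block its Gram matrix is $1$, $\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$ and $0$ in the three cases of (2), which is at most $L$. This proves the first inequality.

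The compression of $\Gamma_s$ commutes with $F_s$. Thus, with $v'=(1-F_s)v$,
$$\langle v|\Gamma_s|v\rangle=\|J_sF_sv\|^2+\langle v'|\Gamma_s|v'\rangle .$$
The last term is at most $\langle v'|Q_s|v'\rangle$. This is at most $\langle v|\nu_sQ_s|v\rangle$, because $1-F_s$ is the projector on $\nu_s\ge1$. $\square$

The point of the next lemma is that $15/8$ is smaller than 2.

**Lemma 4.** *For every $v$, we have $\Psi(Ov)\le\frac{15}8\Psi(v)+\frac{25}8\Lambda(v)$.*

**Proof.** Fix $s$ and the contents $x,y$ of the query registers. Then $O$ is a unitary on the block of $x$, and it commutes with $B_s$. Put $W=1+\frac23B_s$. We claim that
$$W\preceq L\preceq\tfrac{15}8W,\qquad D_sL\preceq\tfrac{25}8B_s .$$
On $|0,0\rangle$ we have $L=W=1$. On the two states with a given nonzero value at $x$ alone or at $x+s$ alone, $W=\mathrm{diag}(1,\frac53)$, and the matrices
$$L-W=\begin{pmatrix}3/4&1/4\\1/4&1/12\end{pmatrix},\qquad\tfrac{15}8W-L=\begin{pmatrix}1/8&-1/4\\-1/4&11/8\end{pmatrix}$$
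are positive semidefinite. On a full block, $B_s=1$, $W=\frac53$ and $3\preceq L\preceq\frac{25}8$. This proves the claim.

It follows that $O^\dagger LO\preceq\frac{15}8W\preceq\frac{15}8L$ and $O^\dagger D_sLO\preceq\frac{25}8B_s$. Let $\nu'_s$ count the full blocks other than that of $x$. Then $\nu_sQ_s=L\otimes\nu'_sQ'_s+D_sL\otimes Q'_s$, and therefore
$$O^\dagger\nu_sQ_sO\ \preceq\ \tfrac{15}8\,L\otimes\nu'_sQ'_s+\tfrac{25}8\,B_s\otimes Q'_s\ \preceq\ \tfrac{15}8\,\nu_sQ_s+\tfrac{25}8\,B_s\otimes Q'_s .$$
It remains to sum over $s$. $\square$

We now bound $\Lambda$ in terms of $\Psi$. Informally, a query can have many opportunities to collide with the record only if the record already has many internal collisions.

**Lemma 5.** *If $v$ is a unit vector of weight at most $t$, then*
$$\Lambda(v)\le2^{t-1}+\sqrt{\tfrac23\,2^t\,\Psi(v)} .$$

**Proof.** On $V^{\otimes k}$, let $x_i$ denote the position held by the $i$th factor, and write $[\,\cdot\,]$ for the projector defined by a condition on positions. For query point $x$, set
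$$E_i=\sum_{s\ne0}[x_i=x+s]\otimes\bigotimes_{j\ne i}q_s,\qquad E=\sum_{i=1}^kE_i .$$
The terms of $E$ with a given $s$ add up to the derivative at $\tau=0$ of $(q_s+\tau P)^{\otimes k}$, where $P$ projects $V$ on position $x+s$. The computation leading to (2) shows that this derivative has compression $(B_s+\frac34D_s)\otimes Q'_s$. Hence $u=\langle v|E|v\rangle$ satisfies $u\ge\Lambda(v)$. We will prove that
$$\|Ev\|^2\le2^{t-1}\langle v|E|v\rangle+\tfrac23\,2^t\,\Psi(v).\tag{3}$$
Since $u^2\le\|Ev\|^2$, the lemma then follows by solving a quadratic inequality in $u$.

Both sides of (3) are sums over the query point and the weight. We may therefore assume that $v$ has a fixed query point $x$ and a fixed weight $k\le t$, and drop its normalization. As $0\preceq E_i\preceq2^{k-1}$,
$$\sum_i\|E_iv\|^2\le2^{k-1}\langle v|E|v\rangle.\tag{4}$$

Now fix $i\ne j$, and expand $v$ according to the positions of these two factors:
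$$v=\sum_{a,b\in G}|x+a,\,x+b\rangle\otimes v_{a,b}.$$
The positions in a record are distinct, so $v_{a,a}=0$. Let $A_d=q_d^{\otimes(k-2)}$ act on the other factors, and put
$$z_{a,b}=\|A_{a+b}^{1/2}v_{a,b}\|,\qquad Z_{ij}=\sum_{a,b}z_{a,b}^2 .$$
The definitions of $E_i$ and $E_j$ give
$$\langle E_iv|E_jv\rangle=\sum_{a,b\ne0}\big\langle\tfrac74v_{a,b}+\tfrac14v_{a,a+b}\,\big|\,A_aA_b\,\big|\,\tfrac74v_{a,b}+\tfrac14v_{a+b,b}\big\rangle .$$

The operators $q_d$ commute and have eigenvalues in $\{\frac32,2\}$. Since $R_{a+b}=R_aR_b$, on a common eigenvector with $q_{a+b}=\frac32$ we have $q_aq_b=3$. Consequently $q_aq_b\preceq2q_d$ for each $d\in\{a,b,a+b\}$, and so
$$0\preceq A_aA_b\preceq2^{k-2}A_d\qquad\text{for }d\in\{a,b,a+b\}.$$
We use $d=a+b$ for $v_{a,b}$, $d=b$ for $v_{a,a+b}$, and $d=a$ for $v_{a+b,b}$. By Cauchy–Schwarz,
$$|\langle E_iv|E_jv\rangle|\le2^{k-2}\sum_{a,b}\big(\tfrac74z_{a,b}+\tfrac14z_{a,a+b}\big)\big(\tfrac74z_{a,b}+\tfrac14z_{a+b,b}\big)\le2^kZ_{ij}.\tag{5}$$
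The last step holds because each of the two factors, as a function of $(a,b)$, has Euclidean norm at most $2\sqrt{Z_{ij}}$.

It remains to compare the $Z_{ij}$ with $\Psi$. The projector $P^s_{ij}=[x_i+x_j\in\{0,s\}]$ commutes with $q_s^{\otimes k}$, and $\nu_sv=\sum_{i<j}P^s_{ij}v$. Therefore
$$\langle v|\nu_sQ_s|v\rangle=\sum_{i<j}\langle P^s_{ij}v|q_s^{\otimes k}|P^s_{ij}v\rangle .$$
The vector $P^s_{ij}v$ lies in the subspace $x_i+x_j=s$. On that subspace the quadratic form of $q_s\otimes q_s$ is that of $\frac{49}{16}+\frac1{16}R_s\otimes R_s$, which is at least $3$. Summing over $s\neq0$ gives
$$\Psi(v)\ge3\sum_{i<j}Z_{ij}=\tfrac32\sum_{i\ne j}Z_{ij}.$$
Together with (4) and (5), this proves (3). $\square$

**Proposition 1.** *For every algorithm and every $t$, we have $\Psi(\psi_t)\le450\cdot2^t$ and $\Lambda(\psi_t)\le18\cdot2^t$.*

**Proof.** Initially $\Psi(\psi_0)=0$. If the first bound holds at time $t$, Lemma 5 gives $\Lambda(\psi_t)\le(\frac12+\sqrt{300})2^t\le18\cdot2^t$. Lemma 4 then gives
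$$\Psi(\psi_{t+1})=\Psi(O\psi_t)\le\big(\tfrac{15}8\cdot450+\tfrac{25}8\cdot18\big)2^t=450\cdot2^{t+1}.\qquad\square$$

We are ready to prove Theorem 1. Let $\Pi$ be the projector on the answer "trivial subgroup". Let $p_0$ be the probability of this answer on a uniformly random function. Let $p_1$ be its probability on a uniformly random $s$-periodic function, averaged over $s\ne0$. By (1),
$$p_0=\|\Pi\psi_T\|^2,\qquad(N-1)p_1=\sum_{s\ne0}\|\Pi J_s\psi_T\|^2 .$$

On $V^{\otimes k}$ we have
$$\frac1N\sum_{s\in G}\Gamma_s=\sum_{I\subseteq\{1,\dots,k\}}\ \frac1N\sum_{s\in G}R_s^{\otimes I},$$
where $R_s^{\otimes I}$ applies $R_s$ to the factors in $I$. Each inner average is the average of a unitary representation, hence an orthogonal projector. For $I=\emptyset$ it is the identity. Since $\Gamma_0=2^k$, it follows that $\sum_{s\ne0}\Gamma_s\succeq N-2^k$. Apply this to $\Pi\psi_T$, and use Lemma 3 and Proposition 1:
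$$Np_0\le\sum_{s\ne0}\|\Pi J_sF_s\psi_T\|^2+451\cdot2^T.\tag{6}$$

Next, Lemma 2(b), Minkowski's inequality, Lemma 3 and Proposition 1 give
$$\Big(\sum_{s\ne0}\|J_s\psi_T-J_sF_s\psi_T\|^2\Big)^{1/2}\le2\sum_{t<T}\sqrt{\Lambda(\psi_t)}\le\frac{2\sqrt{18}}{\sqrt2-1}\,2^{T/2}\le20.5\cdot2^{T/2}.\tag{7}$$
Take square roots in (6) and use (7). As $\sqrt{451}+20.5<42$, we obtain
$$\sqrt{p_0}-\sqrt{p_1}\le42\cdot2^{(T-n)/2}.\tag{8}$$

We may assume $T\le n$. Lemma 1, applied to $G$ and to each $G/\{0,s\}$, then gives $p_0\ge1-\epsilon-o(1)$ and $p_1\le\epsilon+o(1)$. Since $\sqrt{1-\epsilon}-\sqrt\epsilon\ge(1-2\epsilon)/\sqrt2$, inequality (8) yields
$$2^{T-n}\ge\frac{(1-2\epsilon)^2}{3528}-o(1).$$
For large $n$ the right-hand side exceeds $2^{-12}(1-2\epsilon)^2$, and Theorem 1 is proved.

## 4 Arbitrary finite groups

Lemma 2 makes no use of commutativity, and it is enough for the lower bound of Theorem 2.

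**Proposition 2.** *Let $H_1,\dots,H_M$ be distinct subgroups of $G$, each covering $K$ with index $m$. Choose $i$ uniformly, then choose $f$ uniformly among the functions hiding $H_i$. A $T$-query algorithm finds $i$ with probability at most $(26+c_0)(T+1)m^T/M$.*

**Proof.** All these functions factor through $X=G/K$, so we may regard the queries as made on $X$. The left cosets of $H_i$ partition $X$ into blocks of size $m$. Let $J_i,F_i,B_i$ be the corresponding operators.

Distinct points $gK$ and $g'K$ share a block of the $i$th partition exactly when $g^{-1}g'\in H_i\setminus K$. This happens for at most one $i$. Hence $\sum_i\|B_i\psi_t\|^2\le t$.

A basis state kept by $F_iB_i$ has $\phi(x)=0$, so a query that produces it has not increased the weight. Thus $F_iB_iO\psi_t$ has weight at most $t$. Since $B_i$ commutes with $O$, Lemma 2 gives
$$\|J_i\psi_T-J_iF_i\psi_T\|\le2\sum_{t<T}m^{t/2}\|B_i\psi_t\| .$$

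Let $\Pi_i$ be the projector on the answer $i$. Lemma 2(a) gives
$$\sum_i\|\Pi_iJ_iF_i\psi_T\|^2\le m^T\sum_i\|\Pi_i\psi_T\|^2\le m^T.$$
Let $p$ be the success probability when the values on the cosets of $H_i$ are independent and uniform. By (1) and Minkowski's inequality,
$$\sqrt{Mp}\le m^{T/2}+2\sum_{t<T}\sqrt t\,m^{t/2}\le(1+5\sqrt T)\,m^{T/2}.$$
So $p\le26(T+1)m^T/M$. By Lemma 1, requiring distinct values adds at most $c_0T^3/|Y|$. The result follows because $|Y|\ge|G|\ge M$ and $T^3\le(T+1)2^T$. $\square$

For the upper bounds we use the subgroup tests of Ettinger, Høyer and Knill [5, 6]. One query prepares the state $\rho_H$, the uniform mixture of the vectors $|gH\rangle=|H|^{-1/2}\sum_{h\in H}|gh\rangle$. For $H'\le G$, let $P_{H'}$ be the projector that averages right translations by elements of $H'$. To *test* $H'$ on $k$ registers is to measure $\{P_{H'}^{\otimes k},1-P_{H'}^{\otimes k}\}$. For $h'\in G$, the set $Hh'$ equals $H$ if $h'\in H$ and is disjoint from $H$ otherwise. Hence
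$$\operatorname{tr}\big(P_{H'}^{\otimes k}\rho_H^{\otimes k}\big)=|H':H'\cap H|^{-k}.\tag{9}$$
We call a test *correct* if it passes when $H'\le H$ and fails otherwise. All tests are made on the same $k$ registers, which the following union bound allows.

**Lemma 6** (Gao [7])**.** *Let $P_1,\dots,P_r$ be projectors with $\operatorname{tr}(P_i\rho)\ge1-\epsilon_i$. If the measurements $\{P_i,1-P_i\}$ are performed in succession on $\rho$, then all the outcomes $P_i$ occur with probability at least $1-4\sum_i\epsilon_i$.*

For real $j\ge3$ we have $\sum_{m\ge2}m^{-j}\le2^{1-j}$. By the definition of $\kappa=\kappa(G)$, every $K\le G$ therefore satisfies
$$\sum_{H'\text{ covers }K}|H':K|^{-(\kappa+j)}\le2^{1-j}.\tag{10}$$

**Proposition 3.** *We have $\mathrm{QC}(G)\le\lceil\kappa+\log\log|G|+5\rceil$.*

**Proof.** Let $k$ be this number, prepare $\rho_H^{\otimes k}$, and start with $K=\{1\}$. Test the subgroups covering $K$ in a fixed order. As soon as one passes, make it the new $K$ and repeat. If none passes, output $K$.

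For each $H$ there is a unique run in which all tests are correct. It outputs $H$, and $K$ ranges over at most $\log|G|$ proper subgroups of $G$ along the way. In this run $K\le H$ throughout, so a tested subgroup $H'\not\le H$ has $H'\cap H=K$. Apply Lemma 6 to this run, using (9) and (10) with $j=5+\log\log|G|$. The error is at most $4\log|G|\cdot2^{1-j}=1/4$. $\square$

To remove the dependence on $|G|$, we also need to count subgroups downwards. The next lemma rests on two published results in group theory. It is the only step in this paper that depends on the classification of finite simple groups.

**Lemma 7.** *Every $H\le G$ has at most $m^{\kappa+8}$ maximal subgroups of index $m$.*

**Proof.** We may assume $H$ is nontrivial. Let $e(H)$ be the expected number of independent uniform elements needed to generate $H$. Let $\mu(H)$ be the least $\mu$ such that $H$ has at most $m^\mu$ maximal subgroups of index $m$ for all $m\ge2$. Lucchini and Moscatiello proved that $\lceil\mu(H)\rceil-4\le e(H)$ [13]. They also proved that $e(H)\le d+3$ whenever every Sylow subgroup of $H$ can be generated by $d$ elements [12]. It is thus enough to show that the least such $d$ is at most $\kappa+1$.

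Let $P\le G$ be a $p$-group whose minimal number of generators is $d$, and let $\Phi(P)$ be its Frattini subgroup. The quotient $P/\Phi(P)\cong(\mathbb Z/p\mathbb Z)^d$ has at least $p^{d-1}$ subgroups of order $p$. Their preimages cover $\Phi(P)$ with index $p$, so $d-1\le\kappa$. $\square$

**Proposition 4.** *We have $\mathrm{QC}(G)\le\lceil2\kappa+18\rceil$.*

**Proof.** Let $k$ be this number and prepare $\rho_H^{\otimes k}$. As in [6], test all subgroups in order of nonincreasing size, and output the first that passes.

Any subgroup $H'\supsetneq K$ is reached from $K$ by a chain of coverings, and indices multiply along a chain. By (10) with $j=5$,
$$\sum_{H'\supsetneq K}|H':K|^{-(\kappa+5)}\le\sum_{r\ge1}16^{-r}=\frac1{15}.$$
Lemma 7 and descending chains give in the same way
$$\sum_{K\le H}|H:K|^{-(\kappa+13)}\le\sum_{r\ge0}16^{-r}=\frac{16}{15}.$$
If $H'$ is tested before $H$, then $K=H'\cap H$ is a proper subgroup of $H'$ and $|H':K|\ge|H:K|$. Hence
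$$|H':K|^{-k}\le|H':K|^{-(\kappa+5)}\,|H:K|^{-(\kappa+13)}.$$
By (9) and Lemma 6, the error is at most $4\cdot\frac1{15}\cdot\frac{16}{15}<\frac13$. $\square$

Propositions 3 and 4 give the upper bound of Theorem 2. For the lower bound, choose $K$ and $m$ such that exactly $M=m^\kappa$ subgroups cover $K$ with index $m$. Let $T=\mathrm{QC}(G)$; we may assume $T<\kappa$. Proposition 2 gives
$$2^{\kappa-T}\le m^{\kappa-T}\le\tfrac32(26+c_0)(\kappa+1),$$
which is the stated bound with $c=\log\big(\frac32(26+c_0)\big)$. Finally, a nontrivial group has at least two subgroups, so $\mathrm{QC}(G)\ge1$. The two bounds therefore yield $\mathrm{QC}(G)=\Theta(1+\kappa(G))$.
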